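\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{Finite Hilbert stability of arbitrary smooth canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq3$, we determine which smooth canonical curves of genus $g\geq4$ have stable $m^{th}$ Hilbert point. All of them do, except the double covers of curves of genus $h$ with $g>(2m+1)h$, and these are not semistable. The same holds for $m=2$ in large genus, away from triple covers. We also prove that a general canonical curve of genus $g\geq5$ has stable $m^{th}$ Hilbert point for every $m\geq2$.
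\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Alper, Fedorchuk and Smyth proved that the $m^{th}$ Hilbert point $[C]_m$ of a general canonical curve is semistable for all $m\geq2$; see \cite{AFS-even} for even genus and \cite{AFS} for all genera. In this paper we remove the genericity assumption and replace semistability by stability.

\begin{theorem}[Main Result]\label{T:main}
Let $C\subset\PP^{g-1}$ be a smooth canonical curve of genus $g\geq4$, and let $m\geq3$. If $C$ is a double cover of a curve of genus $h$ with $g>(2m+1)h$, then $[C]_m$ is not semistable. In every other case $[C]_m$ is stable.
\end{theorem}

The bound $m\geq3$ is optimal, because the $2^{nd}$ Hilbert point of a trigonal curve is never stable \cite{FJ}. For $m=2$ we prove the following.

\begin{theorem}[Second Hilbert points]\label{T:second}
Let $C$ be a smooth canonical curve of genus $g\geq5$.
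\begin{enumerate}
\item If $C$ lies on no quadric of rank at most $3$, then $[C]_2$ is stable.
\item If $g\geq20000$ and $C$ is not a triple cover of any curve, then the conclusion of Theorem \ref{T:main} holds for $m=2$.
\end{enumerate}
\end{theorem}

This falls short of a complete classification for $m=2$. We do not settle triple covers of irrational curves, nor curves of small genus lying on a quadric of rank $3$.

\begin{corollary}\label{C:main}\hfill
\begin{enumerate}
\item A general canonical curve of genus $g\geq5$ has stable $m^{th}$ Hilbert point for all $m\geq2$.
\item Every smooth trigonal canonical curve of genus $g\geq4$ has stable $m^{th}$ Hilbert point for all $m\geq3$.
\item Let $f$ be a relatively minimal fibration of a smooth projective surface in curves of genus $g\geq4$. Unless the general fiber is a double cover of a curve of genus less than $g/7$, we have $K_f^2\geq\left(\frac{14}{3}-\frac5g\right)\deg f_*\omega_f$.
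\end{enumerate}
\end{corollary}

Let us compare these statements with earlier work. Stability for $m\gg0$ goes back to Mumford and Gieseker \cite{Mu,Gi}. It is shown in \cite{AFS-even} that bielliptic curves are non-semistable for $m\leq(g-3)/2$, and that a general bielliptic curve of odd genus is semistable for larger $m$. Theorem \ref{T:main} says that this phenomenon, extended to all double covers, is the only obstruction. Part (2) of the corollary was predicted in \cite{AFS-even,AFS}. Fedorchuk and Jensen \cite{FJ} proved semistability under the hypothesis of Theorem \ref{T:second}(1), and they expected the general curve to be stable. Genus $4$ is treated completely in \cite{CJL}, and the case $(g,m)=(5,2)$ in \cite{FS}. Lu and Zuo \cite{LZ} proved the inequality in part (3) with the smaller constant $18(g-1)/(4g+3)$ for fibrations that are not double covers.

We apply the numerical criterion directly to $C$. As in \cite{Mu,Gi}, we filter $\HH^0(C,K_C^m)$ by products of members of a flag, and as in \cite{LZ}, we estimate these products by Castelnuovo's method. The idea of balancing a nearly diagonal basis against one concentrated on extreme variables appears in \cite{AFS-even}. These tools control the members of the flag that map $C$ birationally. The main work concerns the other members, for which we construct bases using the subfield of $\CC(C)$ that they generate.

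Section \ref{S:flags} reduces stability to a list of inequalities attached to a flag. Section \ref{S:bases} establishes them for $m\geq3$, and Section \ref{S:second} for $m=2$. In Section \ref{S:non} we destabilize double covers and deduce Corollary \ref{C:main}.

The ground field is $\CC$. We write $a^+=\max(a,0)$, and $[P]$ is $1$ or $0$ according as the statement $P$ is true or false.

\section{Flags of differentials}\label{S:flags}

Fix a smooth non-hyperelliptic curve $C$ of genus $g\geq4$ and an integer $m\geq2$. Set
\[
V=\HH^0(C,K_C),\quad N=(2m-1)(g-1),\quad M=m(2m-1),\quad \mu=\frac{mN}{g}=M-\frac Mg .
\]
Let a non-trivial one-parameter subgroup of $\SL(V)$ act on a basis $x_1,\dots,x_g$ with weights $\rho_1\leq\dots\leq\rho_g$, and put $V_z=\langle x_1,\dots,x_z\rangle$. The point $[C]_m$ is stable (resp., semistable) if and only if, for every such subgroup, $\HH^0(C,K_C^m)$ has a monomial basis of negative (resp., non-positive) weight \cite[Section 2]{AFS}.

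A \emph{system} is a linearly independent set $\B\subset\HH^0(C,K_C^m)$ of products of $m$ elements of $V$. By Noether's theorem, every system extends to a basis consisting of products. Let $s_z(\B)$ be the total number of factors in $\B$ that lie in $V_z$, and let $o_z(\B)=m|\B|-s_z(\B)$ count the others. If the elements of $V_z\smallsetminus V_{z-1}$ are given weight $\rho_z$, a basis of products has weight
\[
-\sum_{z=1}^{g-1}(\rho_{z+1}-\rho_z)\bigl(s_z(\B)-\mu z\bigr).
\]
Expanding its exterior product gives a monomial basis of no greater weight. We also use \emph{random} systems, taking finitely many values; then $s_z$ and $o_z$ denote expectations. Call the flag $V_\bullet$ \emph{stable} if a basis of negative weight exists for all weights as above. The flag is certainly stable if some random system satisfies
\begin{equation}\label{E:direct}
s_z>\mu z\qquad(1\leq z<g).
\end{equation}

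\subsection{Products of subspaces}
For spaces of sections $X$ and $X'$, we write $XX'$ for the span of the products. We call $X$ \emph{birational} if it maps the curve birationally onto its image.

\begin{lemma}\label{L:cast}
Let $W$ be a birational space of dimension $w$ on an irrational curve. Let $\Gamma$ be a general divisor of its moving part, of degree $d$, and let $r(X)$ be the rank of the restriction of $X\neq0$ to $\Gamma$. Then
\[
\dim XW\geq\dim X+r(XW),\qquad r(XX')\geq\min\bigl(d,\ r(X)+r(X')-1\bigr).
\]
Moreover, $r(W)=w-1$, $r(X)=\dim X$ if $X\subsetneq W$, and $r(X)\geq w$ if $X\supsetneq W$.
\end{lemma}
\begin{proof}
Let $s\in W$ define $\Gamma$. The first inequality holds because $sX$ vanishes on $\Gamma$. The second is the usual consequence of the uniform position theorem \cite[Ch.~III]{ACGH}. Only multiples of $s$ in $W$ vanish on $\Gamma$, which gives the two equalities. Finally, let $X\supset W$ have dimension $w+1$. The divisor $\Gamma$ has at least $w$ points, of which $w-1$ may be taken general. By the general position theorem, their span in $\PP^w$ contains no further point of the image curve. Hence $r(X)\geq w$.
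\end{proof}

Let $d_z$ be the degree of the moving part of $V_z$, and let $D_z=\dim V_z^m$. Throughout, \emph{$n$ is the largest index such that $V_n$ is not birational}; thus $2\leq n<g$. Clifford's theorem gives $d_z\geq2z-1$ for $2\leq z<g$. Hence $\dim V_z^2\geq3z-3$ for $z>n$. Furthermore,
\begin{equation}\label{E:clifford}
d_z\geq2z\qquad\text{if $z>n$ and $4\leq z\leq g-3$.}
\end{equation}
Indeed, a line bundle of degree $4z-2$ has at most $\max(2z,4z-1-g)<3z-3$ sections.

For $1\leq z<g$ and $1\leq i\leq m$, put $E_i=\dim V_z^iV_{z+1}^{m-i}$, except that $E_1=D_{z+2}-m-1$ when $z\leq g-2$. Let $E(z)=E_1+\dots+E_m$.

\begin{lemma}\label{L:completion}
Every system $\B$ extends to a basis $\overline\B$, its \emph{completion}, such that for all $z$,
\begin{equation}\label{E:completion}
s_z(\overline\B)\ \geq\ s_z(\B)+\sum_{i=1}^m(E_i-|\B|)^+\ \geq\ E(z)-o_z(\B).
\end{equation}
If $z>n$, then
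\begin{equation}\label{E:E}
E(z)\geq Mz-[z=3]-\begin{cases}2m-1,& z\leq g-2,\\ \binom{m+1}{2}+1,& z=g-1.\end{cases}
\end{equation}
If moreover $m=3$, then
\begin{equation}\label{E:E3}
\begin{gathered}
E_3\geq3z-3+\min(d_z,3z-5),\qquad E_2\geq3z-1+\min(d_z,3z-4),\\
E_1\geq3z-1+\min(d_{z+2},3z+1)\ \ (z\leq g-2),\qquad E_1\geq5z-1\ \ (z=g-1).
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Run through the chain $\dots\subset V_z^m\subset V_z^{m-1}V_{z+1}\subset\dots\subset V_{z+1}^m\subset\cdots$. At each term $X$, adjoin monomial generators of $X$, preserving independence, until the span contains $X$. By then at least $\dim X-|\B|$ monomials have been adjoined. Only $m+1$ monomials in $x_1,\dots,x_{z+2}$ have no factor in $V_z$, so \eqref{E:completion} follows.

For $z>n$, we apply Lemma \ref{L:cast} one factor at a time, starting from $V_z^2$, $V_zV_{z+1}$ and $V_{z+2}^2$. For $m=3$ this gives \eqref{E:E3}. In general it gives
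\begin{align*}
D_z&\geq3z-3+(m-2)(2z-1)-[z=3],\\
\dim V_z^iV_{z+1}^{m-i}&\geq3z-1+(i-1)(2z-1)+(m-i-1)(2z+[z\leq g-2])\quad(i<m),\\
D_{z+2}&\geq3z+3+(m-2)(2z+2).
\end{align*}
Summing yields \eqref{E:E}.
\end{proof}

\subsection{A criterion for stability}
Set
\[
T_z=Mz-m(m-1)\quad(z\leq g-2),\qquad T_{g-1}=M(g-1)-m^2 .
\]
A random system is \emph{adequate} if $s_z\geq T_z$ for all $z$, and in addition $s_1\geq m^2+m-2$ and $s_1>m^2$. For $m\geq3$, Lemma \ref{L:completion} shows that completion achieves $s_z\geq T_z$ whenever $z>n$ and $o_z=0$.

\begin{prop}\label{P:adequate}
A flag with an adequate random system is stable.
\end{prop}
\begin{proof}
The spaces $V_1^{m-1-l}V_iV^l$, with $0\leq l<m$ and $1\leq i\leq g$, form a chain when the pairs $(l,i)$ are ordered lexicographically. Choose a basis $\B^*$ along this chain, adding at the stage $(l,i)$ monomials $x_1^{m-1-l}x_if$ with $\deg f=l$. At least $\dim V_zV^l$ of its members have $m-l$ or more factors in $V_z$. For $2\leq z<g$ and $l\geq1$, Lemma \ref{L:cast} gives $\dim V_zV^l\geq(2l-1)(g-1)+2z-1$. Hence
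\begin{equation}\label{E:t}
s_z(\B^*)\ \geq\ \sum_{l=0}^{m-1}\dim V_zV^l\ \geq\ t_z:=(m-1)^2g+(2m-1)z-m(m-1).
\end{equation}
For $z=1$ the sum equals $t_1-(m-2)$. For $z=g-1$ we can do better, since the factors of $f$ have not been counted. There are $2g-3$ monomials with $l=1$ and $2g-2$ with each $l\geq2$. For each $l$, at most $g-1$ of them have $f=x_g^l$. Thus $s_{g-1}(\B^*)\geq t_{g-1}+(m-1)g-m$.

Take $\B^*$ with probability $\epsilon=\frac{m}{(m-1)g}$, and the completed adequate system otherwise. We have
\[
(1-\epsilon)\bigl(Mz-m(m-1)\bigr)+\epsilon t_z=\mu z,\qquad (1-\epsilon)m=\epsilon\bigl((m-1)g-m\bigr).
\]
So this mixture has $s_z\geq\mu z$ for all $z$, with strict inequality for $z=1$.

Suppose that no basis has negative weight. Then $\rho_1=\rho_2$, and $\B^*$ has the minimal weight $0$. Let $z\geq2$ be the least index with $\rho_z<\rho_{z+1}$. We have $z\neq g-1$, since $T_{g-1}>\mu(g-1)$. By minimality, $\B^*$ contains $D_z>z$ monomials in $x_1,\dots,x_z$, whereas \eqref{E:t} counts only $z$ of them. Thus the mixture has $s_z>\mu z$, a contradiction.
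\end{proof}

\begin{remark}\label{R:slack}
If $m=2$ and $\dim V_zV>g+2z-2$ for some $2\leq z\leq g-2$, the proof needs only $s_z>T_z-1/g$ at that index.
\end{remark}

\subsection{Rows and paths}\label{S:rows}
Let $F=\CC(Y)\subset\CC(C)$ be a subfield of index $k\geq2$. Suppose that $u,y\in V$ are such that $y/u$ generates $\CC(C)$ over $F$. For a non-zero section $f$ of $K_C^a$, write $f/u^a$ as a polynomial in $y/u$ of degree $l<k$. We call $l$ the \emph{level} of $f$. Put $\nu(f)=(l,v)$, where $v$ is the order of the leading coefficient at a fixed general point of $Y$. Sections with distinct values of $\nu$ are independent, and $\nu$ is additive on products whose levels sum to less than $k$.

A finite-dimensional subspace of $F$ has orders $0,1,2,\dots$ at a general point. So, without changing the flag, we may assume that the $x_z$ of level $l$ have successive values $(l,0),(l,1),\dots$. They form \emph{row $l$}. We denote row $0$ by $u_1,u_2,\dots$ and row $1$ by $y_1,y_2,\dots$. We say that $V_z$ has \emph{type} $(\alpha,\beta)$ if its basis is $u_1,\dots,u_\alpha,y_1,\dots,y_\beta$. Then $s_z=S_0(\alpha)+S_1(\beta)$, where $S_l(a)$ counts the factors among the first $a$ members of row $l$.

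Choose an initial segment of a row for each of the $m$ factors. A \emph{path} starts with the product of the first members of these segments, and advances one factor by one step at a time until all factors reach their last members. Paths with distinct total levels less than $k$ together form a system. We use two kinds of path.
\begin{itemize}
\item The \emph{diagonal} path on $l$ copies of $u_1,\dots,u_\alpha$ advances the factors in turn. It has $S_0(a)=l^2a-\binom l2$ for $a<\alpha$, and $S_0(\alpha)=l^2\alpha-l(l-1)$.
\item The \emph{uniform} path takes its steps in a uniformly random order. On average, each factor then takes all its values equally often. This is an elementary substitute for the use of Kempf's theorem \cite{Ke} in \cite{AFS-even}.
\end{itemize}

Row $0$ comes from a linear system on $Y$. Hence, if $V_z$ contains $u_\alpha$ with $\alpha\geq2$, then
\begin{equation}\label{E:degree}
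d_z\geq k(\alpha-1),\qquad\text{and $d_z\geq k\alpha$ unless $Y$ is rational.}
\end{equation}
If $V$ has only rows $0$ and $1$, then a general fiber of $C\to Y$ imposes two conditions on $|K_C|$, so $k\leq3$ by Clifford's theorem. Conversely, if $k=3$ and $Y$ is rational, then only these two rows occur.

\section{Monomial bases and stability}\label{S:bases}

\begin{theorem}\label{T:stable}
Let $m\geq3$. Suppose that $g\leq(2m+1)h$ whenever $C$ is a double cover of a curve of genus $h$. Then every flag is stable.
\end{theorem}

Let $F$ be generated by the ratios of elements of $V_n$, and take $u=x_1$ and $y=x_{n+1}$. Then $V_{n+1}$ has type $(n,1)$. The proof is divided according to $k$ and $m$. If $k\geq3$, then \eqref{E:degree} gives $n\leq g-2$, except when $(g,n)=(4,3)$.

\subsection{Two cases in genus four}
Suppose $(g,n)=(4,3)$ and $k\geq3$. For $l=0,1,2$, multiply the uniform path on $m-l$ copies of $u_1,u_2,u_3$ by $y_1^l$. Each $u_i$ occurs $(6m^2-9m+7)/3>3M/4$ times, so \eqref{E:direct} holds.

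Suppose $(g,n,m)=(4,2,3)$. Let $w$ denote the largest weight of a monomial in a form. Fix a term order refining the weight. The standard monomials of degree $3$ have total weight $-4w(Q)-w(\Phi)$, where $Q$ and $\Phi$ are a quadric and a suitable cubic cutting out $C$. Both are irreducible, and $Q$ involves $x_4$. Hence $w(\Phi)\geq3\rho_2\geq-3\rho_4$, and
\[
w(Q)\geq\max(\rho_1+\rho_4,\,2\rho_2)\geq-\tfrac23\rho_3 .
\]
We are done if $Q$ contains $x_4^2$. Otherwise, smoothness of $C$ gives $w(\Phi)\geq\rho_1+2\rho_4\geq\rho_4-2\rho_3$, which settles the case $\rho_3\leq0$. Since $C$ contains no line, $w(Q)\geq2\rho_3$ or $w(\Phi)\geq3\rho_3$, and this settles the case $\rho_3>0$.

We exclude these two cases from now on.

\subsection{The case $k\geq3$, $m\geq4$}
For $l=0,1,2$, multiply the diagonal path on $m-l$ copies of $u_1,\dots,u_n$ by $y_1^l$. The resulting system has $s_1=m^2+\binom{m-1}{2}$. For $z<n$, the numbers $s_z$ increase in steps of $3m^2-6m+5>M$, so $s_z\geq T_z$. Also,
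\[
s_n-T_n=(m^2-5m+5)n-2(m-2)^2\geq-(2m-2).
\]
We modify the system according to the level of $x=x_{n+2}$.
\begin{itemize}
\item Level $0$: add $u_n^{m-1}x$, $u_n^{m-2}y_1x$ and $u_n^{m-3}y_1^2x$.
\item Level $1$: add $u_n^{m-1}x$, $u_n^{m-2}y_1x$ and $u_n^{m-2}x^2$.
\item Level at least $2$: replace the $m-1$ products $u_{n-1}^iu_n^{m-2-i}y_1^2$ by the $m$ products $u_{n-1}^iu_n^{m-1-i}x$.
\end{itemize}
In each case the values of $\nu$ remain distinct, $s_n$ grows by at least $2m-2$, no earlier $s_z$ drops, and $o_{n+1}\leq m$. By \eqref{E:E} we have $E(n+1)-m\geq T_{n+1}$. So the completion is adequate.

\subsection{The case $k\geq3$, $m=3$}
Here $g\geq5$. We need $s_1\geq10$, $s_z\geq15z-6$ for $z\leq g-2$, and $s_{g-1}\geq15(g-1)-9$.

\subsubsection*{Step 1: $n=2$}
Since $d_3\geq5$, the sections $x_1,x_2,x_3$ satisfy no relation of degree at most $4$. We claim that some $x_ix_jx_4$ with $i,j\leq2$ is not in $V_3^3$. Otherwise $x_1^2x_4$ and $x_2^2x_4$ equal cubic forms $c_1$ and $c_2$ in $x_1,x_2,x_3$, and $x_1x_2x_4$ equals a cubic form $c$. Then $x_2c_1=x_1c$ and $x_2c=x_1c_2$ as polynomials. So $x_1^2$ divides $c_1$, and $x_4\in V_3$, which is absurd.

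Let $\B$ consist of this product and the ten monomials in $x_1,x_2,x_3$. It has $s_1\geq10$, $s_2=22$ and $s_3=32$. As $D_4\geq16$, completion adds at least five monomials in $x_1,\dots,x_4$, and at most three of them have no factor in $V_2$. Hence $s_2(\overline\B)\geq24$. At $z=3$ we have $(E_3,E_2,E_1)\geq(10,13,16)$, so $s_3(\overline\B)\geq39$ by \eqref{E:completion}. Thus $\overline\B$ is adequate.

\subsubsection*{Step 2: the basic system for $n\geq3$}
Let $e>n$ be the first index such that either $V_e$ has a type $(\alpha,\beta)$ with $\alpha\leq4\beta-2$, or $x_{e+1}$ has level at least $2$. Such an index exists. Indeed, if $V$ itself has a type $(\alpha,\beta)$, then $\alpha\leq2\beta+1$ by \eqref{E:degree}, and so $\alpha\leq4\beta-2$ because $g\geq5$.

Let $(\alpha,\beta)$ be the type of $V_e$, and let $x=x_{e+1}$ if $e<g$. For $n<z<e$, the type $(a,b)$ of $V_z$ satisfies $a\geq4b-1$. Hence $G:=\alpha+6-4\beta\geq1$. If $\alpha\leq4\beta-2$, then $\beta\geq2$ and $x_e=y_\beta$.

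Choose $\theta\in\{1,2,3,4\}$ uniformly at random, and put $a_i=\min(4i-2+\theta,\alpha)$ for $1\leq i<\beta$. Take three paths in $V_e$, with factors from rows $(0,0,0)$, $(0,0,1)$ and $(0,1,1)$. The factors from row $0$ move diagonally. When they all equal $u_{a_i}$, the other factors advance from $y_i$ to $y_{i+1}$. Each such advance contributes four more occurrences of $u_{a_i}$. Counting, we find
\begin{align*}
S_0(a)&=14a-4+\min\bigl((a-2)^+,4\beta-4\bigr)\quad(a<\alpha), & S_0(\alpha)&=15\alpha-6-G,\\
S_1(b)&=4\,\mathbb{E}(a_b)+5b-5\quad(1\leq b<\beta), & S_1(\beta)&=4\alpha+5\beta-6 .
\end{align*}
In particular, $s_1=10$, and $S_0(a)\geq15a-6-(a+2-4\beta)^+$ for $a<\alpha$. Moreover, $S_1(b)\geq15b$ whenever $\alpha\geq\max(4,4b-1)$.

If $x$ has level at least $2$, we may add any of the products $xu_\alpha u_i$ with $2\beta\leq i\leq\alpha$. If $x$ has level at most $1$, we may add the three products
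\begin{equation}\label{E:three}
u_\alpha^2x,\qquad u_\alpha y_\beta x,\qquad u_\alpha x^2 ,
\end{equation}
which raise both $S_0(\alpha)$ and $o_e$ by $4$. In both cases the values of $\nu$ remain distinct.

\subsubsection*{Step 3: $\alpha\geq4$ and $e<g$}
If $\alpha\geq4\beta-1$, then $x$ has level at least $2$, and we add all the $xu_\alpha u_i$. This raises $S_0(a)$ by $(a+1-2\beta)^+$ for $a<\alpha$, and $S_0(\alpha)$ by $2(\alpha+1-2\beta)\geq G$. So $s_z\geq15z-6$ for $z\leq e$, and the completion is adequate.

Now let $\alpha\leq4\beta-2$, so that $G\leq4$. If $x$ has level at most $1$, add \eqref{E:three} with probability $G/4$. Otherwise add $xu_\alpha^2$, and also $xu_\alpha u_{\alpha-1}$ if $G\geq3$. Then $s_z\geq15z-6$ for $z<e$, and $o_e\leq G$. The completion is therefore adequate if $E(e)-T_e\geq G$. By \eqref{E:clifford} and \eqref{E:E3}, the difference $E(e)-T_e$ is at least
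\begin{itemize}
\item $4$, if $e\leq g-3$;
\item $1$, $3$ or $5$, if $e=g-2$ and $d_e=2e-1$, $d_e=2e$ or $d_e>2e$, respectively;
\item $2$ or $4$, if $e=g-1$ and $d_e=2e-1$ or $d_e=2e$, respectively.
\end{itemize}
Since $d_e\geq3\alpha-3$, only the following possibilities for $(\alpha,\beta)$ remain:
\[
\begin{array}{ll}
e=g-2,\ d_e=2e-1: &(4,2),\ (5,2),\ (6,2),\ (8,3);\\
e=g-2,\ d_e=2e: &(6,2);\\
e=g-1,\ d_e=2e-1: &(5,2),\ (6,2).
\end{array}
\]
In all of them, \eqref{E:degree} forces $k=3$ and $Y=\PP^1$. For $(6,2)$ and $(8,3)$, add \eqref{E:three} with probability one. The system then has $5e-1$ members and $s_e=15e-7$. This suffices if $e=g-1$. If $e=g-2$, then $E_1\geq5e+1$, so completion adds at least $2$ to $s_e$. We leave $(4,2)$ and $(5,2)$ to Step 5.

\subsubsection*{Step 4: $\alpha=3$ and $e<g$}
Now $V_4$ has type $(3,1)$. If $d_4=7$, then $k=3$ and $Y=\PP^1$ by \eqref{E:degree}, so $e=5$, and $g=6$ by \eqref{E:clifford}. We leave this case to Step 5. Otherwise, at $z=4$ we have $(E_3,E_2,E_1)\geq(16,19,21)$ if $g\geq6$, and $(E_3,E_2,E_1)\geq(16,19,19)$ if $g=5$.

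If $\beta=1$, then $x$ has level at least $2$. Replace $u_3y_1^2$ by $xu_3u_1$, $xu_3u_2$ and $xu_3^2$. We get $17$ products with $s_3=39$ and $s_4=48$. By \eqref{E:completion}, the completion is adequate.

If $\beta=2$, the basic system has $18$ members, with $s_3=38$ and $s_4=50$, and completion raises $s_4$ by at least $4$. If $x$ has level at most $1$, add \eqref{E:three} with probability $1/4$; these products themselves raise $s_4$ by $4$. Otherwise replace $u_3y_2^2$ by $xu_3^2$. In both cases $s_3=39$ and $o_5=1\leq E(5)-T_5$, and the completion has $s_4\geq54$. So it is adequate.

\subsubsection*{Step 5: the remaining trigonal curves}
If $e=g$, then $4\beta-5\leq\alpha\leq2\beta+1$, so $V$ has type $(3,2)$, $(4,2)$, $(5,2)$ or $(7,3)$. Again $k=3$ and $Y=\PP^1$, by the end of Section \ref{S:rows}.

Thus, in every remaining case, $V=\HH^0(\PP^1,\cE)$ has a type $(n_0,n_1)$ with $n_0\leq2n_1+1$, and $\cE$ is an extension of $\cO(n_1-1)$ by $\cO(n_0-1)$. If $d_{g-2}=2g-5$, then the base divisor of $V_{g-2}$ belongs to the $g^1_3$, so $V_{g-2}$ has type $(n_0-1,n_1-1)$. It follows that $V$ has one of the six types in the table below. For $n<z<g$, the type of $V_z$ is either $(z-1,1)$ or one of those in the third column.

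Let $\B'$ be the completion of the three uniform paths in $V_{n+1}$ with rows $(0,0,0)$, $(0,0,1)$, $(0,1,1)$. It has $s_z\geq(14-8/n)z\geq34z/3$ for $z\leq n$. It also has $s_z\geq15z-5$ for $n<z\leq g-2$, and $s_{g-1}\geq15(g-1)-7$.

Next take the same three uniform paths in $V$. They use each $u_i$ and each $y_i$, respectively,
\[
c_0=\frac{14n_0+4n_1-12}{n_0}\qquad\text{and}\qquad c_1=\frac{4n_0+5n_1-6}{n_1}
\]
times. Together with a path with rows $(1,1,1)$, they give a basis of $\HH^0(\Sym^3\cE)$, and hence span $\HH^0(C,K_C^3)$. So the three paths extend to a basis $\B''$ by means of $2n_1+1-n_0$ monomials in the $y_i$. For $V_z$ of type $(a,b)$, the number $s_z(\B'')$ is $ac_0+bc_1$ plus the contribution of these monomials. Each of them contributes $3$ if $b=n_1$. For $g=8$ and $b=2$, the two of them contribute at least $1$. This gives the last column, which is valid for $z>n$.
\[
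\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|l}
g&(n_0,n_1)&\text{other types}&\mu&c_0,\ c_1&\tau&s_4(\B''),\dots,s_{g-1}(\B'')\geq\\ \hline
5&(3,2)&&12&\frac{38}3,\ 8&\frac35&46\\
6&(4,2)&(3,2)&\frac{25}2&13,\ 10&\frac34&49,\ 62\\
7&(5,2)&&\frac{90}7&\frac{66}5,\ 12&1&\frac{258}5,\ \frac{324}5,\ 78\\
8&(5,3)&(4,2),(5,2),(4,3)&\frac{105}8&14,\ \frac{29}3&\frac7{10}&\frac{155}3,\ \frac{197}3,\ \frac{229}3,\ \frac{268}3\\
9&(6,3)&(5,2),(6,2),(5,3)&\frac{40}3&14,\ 11&\frac45&53,\ 67,\ 81,\ 92,\ 106\\
10&(7,3)&(7,2)&\frac{27}2&14,\ \frac{37}3&1&\frac{163}3,\frac{205}3,\frac{247}3,\frac{289}3,\frac{331}3,\frac{368}3
\end{array}
\]
Take $\B''$ with probability $\tau$, and $\B'$ otherwise. In each line $(1-\tau)\frac{34}3+\tau c_0>\mu$, which gives \eqref{E:direct} for $z\leq n$. The last column and the bounds for $\B'$ give \eqref{E:direct} for $z>n$.

\subsection{The case $k=2$}\label{S:double}
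Let $h\geq1$ be the genus of $Y$. The direct image of $K_C$ on $Y$ is $K_Y\oplus A$, where $\deg A=g-1$ and $h^0(A)=g-h$. Put $R=N-h^0(A^m)=(m-1)(g-1)+h-1$. Then
\begin{equation}\label{E:threshold}
g(R-\mu h)=(m-1)(g-1)\bigl(g-(2m+1)h\bigr)-(g-h),
\end{equation}
so our hypothesis gives $R<\mu h$.

Let $U_a$ be the span of $u_1,\dots,u_a$, and let $U'_b$ be the span of the leading coefficients of $y_1,\dots,y_b$. We view both as linear systems on $Y$. Row $0$ spans the sections of a line subbundle of $K_Y\oplus A$. If it has more than $h$ members, this subbundle is $A$; then $V$ has type $(g-h,h)$ and $U'_b\subset\HH^0(K_Y)$. Let $n'$ be the largest index such that $U_{n'}$ is not birational on $Y$. Thus $2\leq n'<n$.

Let $a>n'$, and put $\gamma=\min(h,a-2)$. By the theorems of Riemann--Roch and Clifford, the moving part of $U_a$ has degree at least $a-1+\gamma$. Lemma \ref{L:cast} gives
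\begin{equation}\label{E:Y}
\dim U_a^{l-i}U_{a+1}^iU'_b\geq la+(l-1)(\gamma-1)+i+2(b-1)\qquad(0\leq i<l),
\end{equation}
provided that $b=1$ or $a\geq h+2$. Indeed, $U'_b$ then restricts injectively to a general divisor of $U_a$, so $\dim U_aU'_b\geq a+2b-2$. Each further factor $U_a$ adds at least $a-1+\gamma$, and each factor $U_{a+1}$ adds at least $a+\gamma$.

Put $a_i=2(m-1)(h-1)+2i+m-1$, so that $a_1\geq h+2$. Let $e>n$ be the first index at which the type $(\alpha,\beta)$ of $V_e$ satisfies $\alpha<a_\beta$. If there is none, let $e=g$ and let $(\alpha,\beta)$ be the type of $V$.

We build a system $\B$ in two parts. For level $0$, take the diagonal path on $m$ copies of $u_1,\dots,u_{n'}$, together with $u_{n'+1}$ times the diagonal path on $m-1$ copies. These are independent, because $u_{n'+1}/u_1$ is not in the field generated by $U_{n'}/u_1$. Extend them along the chain
\[
U_{n'+1}^m\subset U_{n'+1}^{m-1}U_{n'+2}\subset\dots\subset U_\alpha^m .
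\]
For level $1$, work with leading coefficients, and do the same with $m-1$ factors from row $0$ and a last factor from $U'_1$. For each $i<\beta$, enlarge $U'_i$ to $U'_{i+1}$ at the point of the chain where the other factors all equal $U_{\max(a_i,n'+1)}$.

Write $\sigma(a)=S_0(a)-Ma$. The four diagonal paths give $\sigma(1)\geq-(m-1)$ and
\begin{equation}\label{E:sigma1}
\sigma(a)\geq(2m-3)(m-2)a-(4m^2-12m+10)\geq-2(m-1)\qquad(2\leq a\leq n').
\end{equation}
For $n'<a\leq\alpha$, let $j(a)=\#\{i<\beta:a_i\leq a\}$. Summing \eqref{E:Y} over $i$ in both levels gives
\begin{equation}\label{E:sigma2}
\sigma(a)\geq(m-1)\bigl(2(m-1)(\gamma-1)+2j(a)-a\bigr)+(m-1)^2[a<\alpha].
\end{equation}
If $a<a_\beta$, the large parenthesis is at least $-m$. This follows from $a<a_{j(a)+1}$ when $\gamma=h$, and from $a\geq3$ and $m\geq3$ when $\gamma=a-2$. Finally, for $1\leq b<\beta$, \eqref{E:Y} gives
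\begin{equation}\label{E:S1}
\begin{split}
S_1(b)&\geq(m-1)a_b+(m-2)(h-1)+2b-2\\
&=Mb+m(2m-3)(h-1-b)+(m-1)^2-2,
\end{split}
\end{equation}
which is at least $Mb$.

If $\alpha<a_\beta$, then $x_e=y_\beta$. These estimates then give $s_z\geq T_z$ for $z<e$, and $\overline\B$ is adequate.

Otherwise $(\alpha,\beta)=(g-h,h)$, and $g\geq a_h+h=(2m+1)h-m+1$. Every $V_z$ of type $(a,b)$ with $b\geq1$ has $a\geq a_b$. By \eqref{E:Y}, $\B$ is a basis with $R$ members of level $1$. Thus $S_1(h)=R$ and $S_0(\alpha)=mN-R>\mu\alpha$.

Let $\B^\circ$ be obtained from $\B$ by choosing the level $0$ part along the chain $U_1^{m-1-l}U_iU_\alpha^l$, as in Proposition \ref{P:adequate}. For $a<\alpha$, Lemma \ref{L:cast} shows that this part contributes to $S_0(a)$ at least
\begin{equation}\label{E:circ}
\sum_{l=0}^{m-1}\dim U_aU_\alpha^l\geq\tbinom m2(g-1)+ma-(m-1)(h+1-a)^+ .
\end{equation}
Take $\B^\circ$ with probability $3/(2g)$, and $\B$ otherwise. To prove \eqref{E:direct}, it suffices to show that $S_0(a)>\mu a$ for $a<\alpha$, and that $S_0(a)+R>\mu(a+h)$ if moreover $a\geq a_h$ and $a>n'$.

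Suppose first that $a<a_h$ or $a\leq n'$. Then $\B$ has $\sigma(a)\geq-2(m-1)$, and level $1$ alone contributes at least $(m-1)^2a-\binom{m-1}2$. Use \eqref{E:circ} with $(h+1-a)^+$ replaced by $h$. The resulting lower bound for $S_0(a)-\mu a$ increases with $a$, and at $a=1$ it exceeds
\[
(m-1)\left(\frac{3m}4-2-\frac{3h/2+m-4}{g}\right).
\]
This is positive, because $g\geq(2m+1)h-m+1$.

Suppose now that $a\geq a_h$ and $a>n'$, and put $c=\alpha-a\geq1$. By \eqref{E:sigma2}, $\B$ has
\[
S_0(a)+R\geq M(g-c)+(m-1)c-(m^2+m-1).
\]
By \eqref{E:circ}, the same bound minus $\binom m2(g-2c)$ holds for $\B^\circ$. So the mixture satisfies
\[
S_0(a)+R-\mu(a+h)\geq(m-1)(c-1)+\frac{m(m-1)}4-\frac{m(m+1)}{2g}\,c .
\]
The right side is positive, since $g\geq m+2$. As $R<\mu h$, we also get $S_0(a)>\mu a$. This completes the proof of Theorem \ref{T:stable}.\qed

\section{The second Hilbert point}\label{S:second}

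Let $m=2$. Now $T_z=6z-2$ and $E(z)=D_z+D_{z+2}-3$ for $z\leq g-2$, while $T_{g-1}=6(g-1)-4$.

We use a classical consequence of Castelnuovo's lemma \cite[Ch.~III, \S2]{ACGH}. An integral non-degenerate curve of degree at least $2r+1$ in $\PP^r$, $r\geq4$, that lies on $\binom{r-1}2$ independent quadrics lies on a surface of minimal degree. Consequently:
\begin{itemize}
\item[$(*)$] If $z>n$, $5\leq z<g$ and $D_z=3z-3$, then $V_z$ maps $C$ into a rational normal surface scroll, possibly a cone, or else $z=6$ and it maps $C$ into a Veronese surface.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:second}(1)]
The surfaces in $(*)$ lie on quadrics of rank $3$. The same is true of the scroll of a trigonal curve, so $C$ is not trigonal. If $g=5$, then $C$ is cut out by a net of quadrics. The nets that do not define a smooth curve form a hypersurface in the Grassmannian, and all other nets have finite stabilizers. Hence the latter are stable, as in \cite[Proposition 4.2]{MFK}.

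Let $g\geq6$. The quadrics of rank at most $3$ in $z\geq2$ variables form a cone of dimension $3z-3$, so $D_z\geq3z-3$. By $(*)$, $D_z\geq3z-2$ for $\max(n,4)<z<g$. Thus $E(z)\geq T_z$ in that range.

If $n\geq4$, choose a basis of $V_n^2$ along the chain of Lemma \ref{L:completion}, and add $x_{n+1}x_i$ for $i\leq n$. This system has $s_1\geq5$, $s_z\geq D_z+D_{z+1}-1+z\geq7z-4$ for $z<n$, and $s_n\geq7n-6$. Its completion is adequate.

Suppose $n\leq3$, so that $D_5\geq13$. Let $\B$ consist of the six monomials in $x_1,x_2,x_3$. Every monomial basis of $V_5^2$ containing $\B$ has $s_1\geq4$, $s_2\geq3+(13-6)=10$ and $s_3\geq6+(13-3)=16$. If $D_4=10$, then $\overline\B$ also has $s_1\geq5$ and $s_4\geq22$, so it is adequate.

If $D_4=9$, then $V_4$ maps $C$ into a smooth quadric. Since $C$ is not trigonal, $d_4\geq8$. By Clifford's theorem, a general moving divisor of $V_4$ imposes at least five conditions on $V$. So $\dim V_4V\geq g+7$ by Lemma \ref{L:cast}, and Remark \ref{R:slack} applies at $z=4$.

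For $g\geq7$, the basis $\B_0=\overline\B$ has $s_z\geq T_z$ for all $z$. For $g=6$, let $\B_0$ extend $\B$ along $V_4^2\subset V_4V_5\subset V_4V\subset V^2$. These spaces have dimensions at least $9,12,13,15$, and again $s_z\geq T_z$ for all $z$.

One of $x_1x_4$ and $x_1x_5$ is not in $V_3^2$. Otherwise $C$ lies on a pencil of quadrics $x_1v+f(x_2,x_3)$, and some member has rank at most $3$. Add this product to $\B$ and complete. The resulting basis $\B_1$ has $s_1\geq5$, and $s_z\geq T_z$ for $z\neq4$. Taking $\B_1$ with small positive probability, and $\B_0$ otherwise, finishes the proof.
\end{proof}

We turn to the stability assertion of Theorem \ref{T:second}(2). Assume that $g\geq20000$, that $C$ is not a triple cover, and that $g\leq5h$ for every double cover. Let $j<g$ be the largest index with $j\leq n$ or $D_j\leq3j-3$. Then $E(z)\geq T_z$ for $z>j$, and $E(z)\geq6z-1$ for $j<z\leq g-3$.

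\begin{lemma}\label{L:small}
Suppose $j\leq72$. If a random basis has $s_z\geq6z-5$ for $z\leq72$, and $s_z\geq E(z)$ for $z>72$, then the flag is stable.
\end{lemma}
\begin{proof}
Let $\B_t$ be the completion of $\{x_1x_i:i\leq t\}$. It has $s_z\geq t+z$ for $z\leq t$, and $s_z\geq E(z)-(t-z)^+$ for all $z$. In particular, $s_z\geq6z-1-2t/3$ for $72<z\leq g-3$.

Let $t_1=1080$ and $t_0=15t_1$. Take $\B_{t_0}$ with probability $3/(2t_0)$, $\B_{t_1}$ with probability $3/t_1$, and the given basis otherwise. For $z\leq72$, the two new bases improve the bound $6z-5$ by more than $1$ and $2$, respectively. For $72<z\leq t_1$, they change the bound $6z-1$ by at least $+1$ and $-2$. For $t_1<z\leq t_0$, they change it by at least $-1$ and $0$. Beyond $t_0$ nothing is lost. So the mixture is adequate.
\end{proof}

If $j>\max(n,6)$, let $F$ be the rational subfield given by the ruling of the scroll in $(*)$; its index is $k\geq4$. Otherwise let $F$ be generated by the ratios in $V_n$; then $k=2$ or $k\geq4$.

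\subsection{The case $k\geq4$}
Let $P=V_p$ be the largest member of the flag that spans an $F$-vector space of dimension at most $2$. Then $n<p<g$, by the end of Section \ref{S:rows}. Also $p\geq j$, unless $j\leq6$. Put $x=x_{p+1}$.

We construct a system from uniform paths in some $V_e$ with $e>p$, in such a way that the members of each row occur equally often. Let $n_l$ be the length of row $l$ in $V_e$. Let $\sigma_l$ be the number of factors from that row, minus $6n_l$. It suffices to achieve the following for the rows meeting $V_{e-1}$.
\begin{enumerate}
\item If $p<72$, then $e=p+1$ and the negative $\sigma_l$ sum to at least $-5$. Lemma \ref{L:small} then applies, since $E(z)\geq6z-3$ for $p<z\leq72$.
\item If $p\geq72$, then at most one $\sigma_l$ is negative, this one is at least $-2$, and its row has at least two members. The completion is then adequate.
\end{enumerate}

Suppose first that $xP$ meets the $F$-span of $P^2$ only in $0$. Define rows using any $F$-independent $u,y\in P$, and let $e=p+1$. Take the paths $(0,0)$, $(0,1)$, $(1,1)$, and the products $xx_i$ with $i\leq p$. Then $\sigma_0=n_1-3$ and $\sigma_1=n_0-3$, as required.

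Otherwise, choose $0\neq u\in P$ with $xu$ in that span, and choose $y\in P\smallsetminus Fu$. Then $x$ has level $2$. If $p<72$, let $e=p+1$. If $p\geq72$, let $e$ be the first index at which either $n_2=4$ or $x_e$ has level at least $3$.

This index exists. If not, rows $0$ and $1$ of $V$ span a birational space $P'$ of dimension at least $g-3$, so $\dim P'^2\geq3g-12$. The $n_1$ products $xy_i$ are independent modulo $P'^2$, so $n_1\leq9$. But $n_0\leq(g+1)/2$ by \eqref{E:degree}, which forces $g\leq25$.

Take the paths $(0,0)$ and $(0,1)$. Add the path $(0,2)$ with probability $q$, and $(1,1)$ otherwise. Add the products $x_eu_i$ with probability $q'$, and the path $(1,2)$ otherwise; here $q'=0$ unless $x_e$ has level at least $3$. Then
\begin{align*}
\sigma_0&=n_1-n_0-3+q(n_0+n_2-1)+q'n_0,\\
\sigma_1&=n_0+n_2-4-q(4n_1-2)-q'(n_1+n_2-1),\\
\sigma_2&=q(n_0+n_2-1)+(1-q')(n_1+n_2-1)-6n_2 .
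\end{align*}
If $p<72$, let $q=(n_0-n_1)^+/n_0$. Since $(n_0-n_1)(4n_1-2)\leq n_0^2-n_0$, we get $\sigma_0\geq-3$ and $\sigma_1\geq-2$.

If $p\geq72$, put $\Delta=(n_0-n_1+1)^+$, and note that $\Delta+n_1\geq36$.
\begin{itemize}
\item If $n_2=4$, let $q=\Delta/(n_0+3)$. Then $\sigma_1\geq0$, since $\Delta(4n_1-2)\leq(n_0+\frac12)^2$.
\item If $n_2\leq3$, let $q=q'=\Delta/(2n_0)$. When $\Delta>0$, we have $n_0\geq36$ and $\sigma_1\geq n_0-3-5(n_0+1)^2/(8n_0)>0$. When $\Delta=0$, we have $\sigma_1\geq n_0-3$.
\end{itemize}
In both cases $\sigma_2\geq0$ and $\sigma_0\geq-2$, and $\sigma_0<0$ only if $n_0\geq35$. This gives (2).

\subsection{The case $k=2$}
We use the construction of Section \ref{S:double}. Formulas \eqref{E:Y}--\eqref{E:circ} remain valid, with $a_i=2h+2i-1$ and $h\geq4000$. If $n<72$, then $e=n+1$ and $\sigma(a)\geq-3$, so Lemma \ref{L:small} applies. Assume that $n=j\geq72$. By \eqref{E:S1}, $S_1(b)\geq6b-[b=h-1]$ for $b<\beta$.

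Suppose $\alpha<a_\beta$. Then $s_1\geq5$, and $\sigma(a)\geq-2$ for all $a$. A member of the flag of type $(a,h-1)$ preceding $V_e$ has $a\geq4h-3$, and then $\sigma(a)\geq-1$ unless $a=\alpha=4h-2$. If $(\alpha,\beta)=(4h-2,h)$, postpone the last enlargement of $U'$ from $U_{\alpha-1}$ to $U_\alpha$. This gives $S_1(h-1)\geq6(h-1)$ and keeps $\sigma\geq-2$. In all cases the completion is adequate.

Otherwise $\alpha=g-h\in\{4h-1,4h\}$. Then $S_1(b)\geq\mu b$ for $b<h$, and $S_0(\alpha)>\mu\alpha$. For $a<\alpha$, the basis $\B$ has $\sigma(a)\geq-2$. We claim that $\sigma(a)\geq-1$ for $a\leq h$. For $a<n'$ this comes from the diagonal paths. For $n'\leq a\leq h$, level $1$ contributes at least $a$, and level $0$ contributes at least $(2a-1)+\dim U_{a+2}^2-3\geq5a-1$.

The basis $\B^\circ$ has $S_0(a)\geq g-1+3a-(h+1-a)^+$. Take it with probability $2/g$, and $\B$ otherwise. Then $S_0(a)>\mu a$ for all $a$. It remains to consider $V_{g-1}$ of type $(4h-1,h)$, where $g=5h$. The last vector $u_\alpha$ occurs at most $4$ times in $\B$, and at most $\alpha+2$ times in $\B^\circ$. So it occurs fewer than $28/5<\mu$ times on average, which is \eqref{E:direct} for $z=g-1$. This proves the stability assertion of Theorem \ref{T:second}(2).\qed

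\section{Non-semistability results}\label{S:non}

The next statement extends the computation made for bielliptic curves in \cite{AFS-even}. It completes the proofs of Theorems \ref{T:main} and \ref{T:second}.

\begin{theorem}
Let $m\geq2$, and let $C$ be a double cover of a curve of genus $h$ with $g>(2m+1)h$. If $(m,g,h)\neq(2,6,1)$, then $[C]_m$ is not semistable.
\end{theorem}
\begin{proof}
In the notation of Section \ref{S:double}, $V=\HH^0(A)\oplus\HH^0(K_Y)$. Give the two summands the weights $-h$ and $g-h$. The monomials with no factor in $\HH^0(K_Y)$ lie in $\HH^0(A^m)$. Hence every monomial basis has at least $R$ factors in $\HH^0(K_Y)$, and its weight is at least $gR-hmN=g(R-\mu h)$. This is positive by \eqref{E:threshold}.
\end{proof}

The excluded case is strictly semistable by \cite{FJ}.

\begin{proof}[Proof of Corollary \ref{C:main}]
A general curve has no involution. It lies on no quadric of rank at most $3$, by the Gieseker--Petri theorem; see \cite[Section 2]{FJ}. This gives (1).

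If a trigonal canonical curve is a double cover of a curve of genus $h\geq1$, the Castelnuovo--Severi inequality gives $g\leq2h+2\leq7h$. This gives (2).

In (3), the general fiber has semistable $3^{rd}$ Hilbert point. The theorem of Cornalba and Harris \cite{CH}, in the form given in \cite[Theorem 1.5]{St}, then states that $g\deg f_*\omega_f^3\geq15(g-1)\deg f_*\omega_f$. We conclude using $\deg f_*\omega_f^3=3K_f^2+\deg f_*\omega_f$.
\end{proof}

\end{document}
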